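\documentclass[oneside,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Fp}{\mathbb{F}_{p}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\LSym}{\mathrm{LSym}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\lin}{\mathrm{lin}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\ls}{\mathsf{s}}
\newcommand{\lt}{\mathsf{t}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
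\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assumption}[thm]{Assumption}

\calclayout

\begin{document}

\title{Smith--Toda complexes exist when $p>2(n+1)^{4}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that at every prime $p>2(n+1)^{4}$ there is a finite spectrum whose Brown--Peterson homology is $BP_{*}/(p,v_{1},\ldots,v_{n})$. Together with Nave's non-existence theorem, this places the largest height of a Smith--Toda complex between two powers of the prime.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The chromatic filtration is governed by the invariant ideals $I_{n+1}=(p,v_{1},\ldots,v_{n})$ of $BP_{*}$. A \emph{Smith--Toda complex} $V(n)$ is a finite $p$-local spectrum such that $BP_{*}V(n)\simeq BP_{*}/I_{n+1}$ as a comodule. The periodicity theorem \cite{HS} realizes the quotient by sufficiently high powers of the $v_{i}$, but it gives no control over the exponents.

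The classical examples are due to Adams, Smith and Toda, who constructed $V(n)$ for $n\leq 3$ and $p>2n$ \cite{Adams,Smith,Toda}. In the other direction, Nave proved that $V((p+1)/2)$ does not exist for $p\geq 7$ \cite{Nave}.

After chromatic localization, the question is settled by algebra once the prime is quadratic in the height. Pstr\k{a}gowski showed that if $2p>n^{2}+n$ and $p>n+1$, then every $E(n)_{*}E(n)$-comodule is the homology of a spectrum, and that if $p>n^{2}+n+1$, then the whole $E(n)$-local homotopy category is algebraic \cite{Pst}; see also \cite{BSS,PP}. These results rest on the finite homological dimension of the category of comodules.

No such argument applies to finite spectra. The category of $BP_{*}BP$-comodules has infinite homological dimension at every prime, and the obstruction groups are non-zero already for $V(4)$. This complex was constructed only recently, by OpenAI at $p=1009$ \cite{OAI4} and then by Angeltveit for $p\geq 11$ \cite{Ang}. OpenAI also proved that for each $n$ there is some prime at which $V(n)$ exists \cite{OAI}. That proof uses an ultraproduct and gives no bound on the prime.

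Here we show that for finite spectra, just as for local ones, it is enough for the prime to be polynomial in the height.

\subsection{Statement of results}

\begin{thm}[\ref{thm:main}]
\label{thm:intro}
If $p>2(n+1)^{4}$, then the Smith--Toda complex $V(n)$ exists.
\end{thm}

Let $N(p)$ be the largest $n$ for which $V(n)$ exists. Since $V(n-1)$ is a skeleton of $V(n)$, \textbf{Theorem \ref{thm:intro}} and Nave's theorem give
\[
(p/2)^{1/4}-2\ \leq\ N(p)\ \leq\ (p-1)/2\qquad\text{for } p\geq 7.
\]
We do not claim that the exponent $4$ is optimal, and for $n\leq 4$ the bounds quoted above are much better than ours.

The construction also produces a multiplication, and it realizes the Greek letter families in a polynomial range.

\begin{thm}[\ref{thm:main}]
If $p>2(n+2)^{4}$, then $V(n)$ can be chosen to be a homotopy associative and homotopy commutative ring spectrum.
\end{thm}

\begin{cor}[\ref{cor:greek}]
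If $n\geq 1$ and $p>2(n+1)^{4}$, then all of the Greek letter elements $\alpha^{(n)}_{t}$, $t\geq 1$, are permanent cycles in the Adams--Novikov spectral sequence of the sphere.
\end{cor}

\subsection{Overview of the approach}

Our starting point is the same as that of \cite{OAI}: the class $v_{k+1}$ should be a $p$-th power operation on $v_{k}$. Since Smith--Toda complexes are not $\mathbb{E}_{\infty}$-rings, the operation has to be constructed in a universal example. Informally, we think of $V(k-1)$ as a Koszul complex
\[
A=\Lambda(\tau_{0},\ldots,\tau_{k-1}),\qquad \partial\tau_{j}=x_{j}=\sum_{I\subseteq\{0,\ldots,j-1\}}\gamma_{j,I}\,\tau_{I},
\]
and let $\cU$ be the graded $\mathbb{E}_{\infty}$-ring generated by the coefficients $\gamma_{j,I}$. We normalize degrees so that $\tau_{j}$ has degree $-1$; then $\gamma_{j,I}$ has degree $|I|-2$. There are three steps:
\begin{enumerate}
\item construct the $\cU$-module $A$, its multiplication, and maps between such Koszul complexes;
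\item compare $\cU$ with a derived commutative ring, which has a Frobenius modulo $p$, and lift the Frobenius twist of $x_{k-1}$;
\item specialize to the sphere and identify the lift with $v_{k}$.
\end{enumerate}

The bound on the prime is decided by a connectivity estimate for $A$. A monomial in the $\gamma_{j,I}$ can be pictured as a forest whose leaves are the constant terms $\gamma_{j,\emptyset}$. The obstructions in step (1) involve power operations on the constant terms, and so come from forests with at least $p$ leaves. The quadratic coefficients have degree zero, and a binary tree with $n$ levels can have exponentially many leaves. Thus, counting monomials can only give a bound exponential in $n$.

Our main observation is that the large trees cancel. The quadratic coefficients are the structure constants of a nilpotent Lie algebra of dimension at most $n$. Its lower central series degenerates it to a graded Lie algebra whose weights are at most linear in $n$, and for such a grading a forest with few roots and many leaves has weight of a definite sign. In the language of invariant theory every point is unstable, and one expects the cohomology to vanish as in Teleman's quantization theorem \cite{Tel}. In \S\ref{sec:instability} we prove such an estimate for $\mathbb{E}_{\infty}$-rings, by an induction which needs no Lie theory.

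In \S\ref{sec:koszul} we deduce that, in a suitable filtered category, multiplications on $A$ and maps into $A$ exist and are unique. The idea of filtering so as to make the obstructions to a multiplication vanish is due to Burklund \cite{Bur}. Steps (2) and (3) are carried out in \S\ref{sec:frobenius} and \S\ref{sec:construction}.

Universal rings of Koszul coefficients, the use of connectivity in weights proportional to $p$, and detection by power operations in $MU$ all appear in \cite{OAI}. There, the multiplications come from the rationality of the ultraproduct, and the operation is a normalized permutation power. Our proofs do not depend on that paper.

\subsection{Notation and conventions}

All spectra are localized at a prime $p\geq 5$, the sphere is denoted by $S$, and $\KK$ is an algebraic closure of $\Fp$. A \emph{ring} is an $\mathbb{E}_{\infty}$-ring, $\Sym=\bigoplus\Sym^{m}$ is the free algebra functor, and we call $m$ the \emph{exponent}. For a real number $t$, \emph{$t$-connective} means that $\pi_{d}=0$ for $d<t$.

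Objects are graded by a lattice $\Gamma$ of \emph{weights}. We write $X_{\chi}$ for the part of weight $\chi$, $\pi_{d,\chi}X$ for its homotopy groups, $X(\chi)$ for the shift in weight, and $\omega_{!}$ for regrading along a homomorphism $\omega$. A module is \emph{finite} if it is a finite extension of shifts of the ring, its \emph{cells}. For a homomorphism $\sigma\colon\Gamma\to 2\ZZ$, the \emph{shearing} functor $X_{\chi}\mapsto\Sigma^{-\sigma(\chi)}X_{\chi}$ is symmetric monoidal on graded $\Zp$-modules \cite[\S3.3]{Rak}.

A ring $R$ is \emph{connected} if some homomorphism $\ell\colon\Gamma\to\ZZ$ is positive on all of its non-zero weights. In this case, a module $N$ on whose weights $\ell$ is bounded below has an exhaustive increasing filtration with quotients $R\otimes_{R_{0}}(R_{0}\otimes_{R}N)_{\chi}$, obtained by attaching cells in order of $\ell$. We call it the \emph{cell filtration}.

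\section{An instability estimate}
\label{sec:instability}

This section concerns rings built by adjoining generic sections of complexes, one at a time. We show that the connectivity of a module over such a ring can be tested at certain graded points. Throughout, we fix an integer $b\geq 1$ and a real number $\epsilon$ with
\[
2/p\leq\epsilon\leq 1/(3b).
\]

\begin{defin}
A $\ZZ$-graded $\KK$-module $X$ has \emph{level at least $t$}, written $X\geq t$, if $\pi_{d,w}X=0$ whenever $d+\epsilon w<t$. A module over a graded $\Fp$-algebra or $\KK$-algebra $R$ is of \emph{finite type} if it is a finite extension of modules $R\otimes X$, where $X$ is concentrated in one weight, is bounded below and has finite-dimensional homotopy groups.
\end{defin}

We begin with a single step over a field. Let $E$ be a finite $\ZZ$-graded $\KK$-module, put $H^{i}=\pi_{-i}E$, and let
\[
\cF=\Sym_{\KK}(\Sigma^{-2}E^{\vee}).
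\]
This ring is bigraded by the weight $w$ and the exponent $e$. A class in $H^{i}$ of weight $s$ contributes a generator of degree $i-2$ with $(w,e)=(-s,1)$. If $X$ is bigraded, we write $X^{(s)}$ for $X$ with the single grading $w+se$. The part $X_{e=0}$ is a summand of every $X^{(s)}$.

\begin{defin}
Fix an integer $s_{0}\geq 0$, the \emph{default weight}. We say that $(E,s_{0})$ is \emph{admissible} if
\begin{enumerate}
\item $H^{i}=0$ for $i\leq 0$, and the weights of $H^{i}$ are at most $ib$;
\item the weights of $H^{1}$ are less than $s_{0}$, and those of $H^{2}$ are at least $s_{0}$.
\end{enumerate}
A \emph{test pair} is either $(0,s_{0})$, or $(y,s)$ with $y\in H^{2}$ non-zero and homogeneous of weight $s$.
\end{defin}

A test pair determines a graded map $\cF^{(s)}\to\KK$, which factors through the ordinary polynomial ring $P$ of functions on $H^{2}$. We write $y^{*}N$ for the base change of $N^{(s)}$ along it.

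\begin{lemma}
\label{lem:polynomial}
Let $(E,s_{0})$ be admissible and let $N$ be a bigraded $P$-module of finite type. If $y^{*}N\geq t$ for every test pair, then $N_{e=0}\geq t-\dim H^{2}$.
\end{lemma}

\begin{proof}
Choose coordinates $y_{1},\ldots,y_{q}$ on $H^{2}$ dual to classes of weights $s_{1}\leq\cdots\leq s_{q}$, and recall that $s_{0}\leq s_{1}$. For $0\leq i\leq q$ let
\[
Q_{i}=P[y_{i}^{-1}]/(y_{i+1},\ldots,y_{q}),
\]
where nothing is inverted when $i=0$. The local cohomology triangles give $P$ a finite filtration with quotients
\[
\Sigma^{i-q}H^{q-i}_{(y_{i+1},\ldots,y_{q})}(P[y_{i}^{-1}]).
\]
The local cohomology module is an increasing union of extensions of copies of $Q_{i}$, shifted by monomials in $y_{i+1}^{-1},\ldots,y_{q}^{-1}$. In the grading $w+s_{i}e$, the variable $y_{l}$ has weight $s_{i}-s_{l}$, so these monomials have non-negative weight. It is therefore enough to show that $(N\otimes_{P}Q_{i})^{(s_{i})}\geq t$.

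In the same grading, $Q_{i}$ is concentrated in non-negative weights, and each weight is free over the weight zero part $Q_{i}^{0}$. Filtering $Q_{i}$ by weight, we reduce to showing that $(N\otimes_{P}Q_{i}^{0})^{(s_{i})}\geq t$. Each weight of this module is bounded below and has finitely generated homotopy groups over the finitely generated $\KK$-algebra $Q_{i}^{0}$. By Nakayama's lemma, its connectivity can be tested at the closed points. These are the origin if $i=0$, and non-zero classes of weight $s_{i}$ if $i>0$, so the hypothesis applies.
\end{proof}

\begin{lemma}
\label{lem:onestep}
Let $(E,s_{0})$ be admissible and let $N$ be a bigraded $\cF$-module of finite type. If $y^{*}N\geq t$ for every test pair, then $N_{e=0}\geq t-\dim H^{1}-\dim H^{2}$.
\end{lemma}

\begin{proof}
Write $\cF=\cF'\otimes\cF''$, where $\cF'$ is free on the generators of degree zero and $\cF''$ on the others. By \textbf{Lemma \ref{lem:sym}}, $\pi_{*}\cF'=P\otimes G'$, where the part of $G'$ of exponent $m$ lies in degrees at least $m$. Filter $\cF'$ by its connective covers and $\cF''$ by the exponent. This filters $N$ with associated graded
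\[
(N\otimes_{\cF}P)\otimes G,\qquad G=G'\otimes\pi_{*}\cF''.
\]
Since $N$ is of finite type, the filtration is finite in each degree of $N_{e=0}$. By \textbf{Lemma \ref{lem:polynomial}}, it is enough to show that $G^{(s)}\geq-\dim H^{1}$ for all $s\geq s_{0}$.

Now $G$ is a tensor product with one factor for each basis element of $H^{*}$. Consider the part of exponent $m$ in the factor belonging to a class in $H^{i}$.
\begin{itemize}
\item If $i=1$, it has degree at least $-1-2m/p$ by \textbf{Lemma \ref{lem:sym}}, and weight at least $m$. Its level is at least $-1$, as $\epsilon\geq 2/p$.
\item If $i=2$, it has degree at least $m$ and weight at least $-2mb$.
\item If $i\geq 3$, it has degree at least $m(i-2)$ and weight at least $-imb$.
\end{itemize}
In the last two cases the level is non-negative, as $\epsilon\leq 1/(3b)$.
\end{proof}

\begin{defin}
A \emph{tower} is a sequence of $\ZZ^{j}$-graded rings
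\[
R_{0}=\Fp,\qquad R_{j}=\Sym_{R_{j-1}}(\Sigma^{-2}E_{j}^{\vee}(e_{j})),
\]
where $E_{j}$ is a finite $R_{j-1}$-module and $e_{j}$ is the new basis vector, together with a default weight for each step. A \emph{point} $z$ of $R_{j}$ is a homomorphism $\lambda\colon\ZZ^{j}\to\ZZ$ and a map of graded rings $\lambda_{!}R_{j}\to\KK$. We write $z^{*}$ for the base change along it.

\emph{Test points} are defined inductively. The unique point of $R_{0}$ is a test point. If $z$ is a test point of $R_{j-1}$, then a test pair $(y,s)$ for $z^{*}E_{j}$ extends $z$ to a test point of $R_{j}$ with $\lambda(e_{j})=s$.
\end{defin}

\begin{thm}
\label{thm:instability}
Let $R_{0},\ldots,R_{J}$ be a tower. Suppose that for each $j$ and each test point $z$ of $R_{j-1}$, the complex $z^{*}E_{j}$ is admissible and $\dim H^{1}+\dim H^{2}\leq c_{j}$. Let $N$ be an $R_{J}$-module of finite type such that $z^{*}N\geq t$ at every test point. Then $N_{\chi}$ is
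\[
\Big(t-\sum_{j}c_{j}-\epsilon\max_{\lambda}\lambda(\chi)\Big)\text{-connective},
\]
where $\lambda$ ranges over the gradings of the test points.
\end{thm}

\begin{proof}
Replacing $N$ by $N(-\chi)$, we can assume that $\chi=0$. We induct on $J$, the case $J=0$ being trivial. Let $N'$ be the part of $N$ on which the last coordinate of the weight vanishes. It is an $R_{J-1}$-module of finite type, since extended powers of finite modules are of finite type.

If $z$ is a test point of $R_{J-1}$, then base change along $z$ turns $R_{J}$ into the ring $\cF$ associated with $z^{*}E_{J}$. It turns $N$ into a bigraded $\cF$-module whose part with $e=0$ is $z^{*}N'$. Thus $z^{*}N'\geq t-c_{J}$ by \textbf{Lemma \ref{lem:onestep}}, and the inductive hypothesis applies to $N'$.
\end{proof}

\section{Universal Koszul complexes}
\label{sec:koszul}

We now construct the rings which classify Koszul complexes and maps between them. The estimate of \S\ref{sec:instability} will show that all of the obstructions met along the way vanish.

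\begin{assumption}
\label{ass}
From now on, $r\geq 1$ is an integer and $p>2(r+1)^{4}$. We put
\[
a=2r,\qquad b=4r^{2},\qquad c=\tfrac{1}{3}(r^{3}-r)+r^{2}.
\]
Expanding the polynomials shows that
\begin{equation}
\label{eq:ineq}
p\geq 6b,\qquad p>6r(c+4),\qquad p\geq 4(r-1)b,\qquad p\geq 2c+4b.
\end{equation}
\end{assumption}

Our lattices will have a basis indexed by \emph{variables}, each of which carries a number $j\geq 0$. For a weight $\chi$, we write $|\chi|$ for the sum of its coordinates, and $\|\chi\|$ for the maximum of $\lambda(\chi)$ over all $\lambda$ taking values in $[a,b]$ on the basis. The function $\|-\|$ is subadditive. For a set $I$ of variables, $e_{I}$ is the sum of the corresponding basis vectors.

Let $\sigma$ be the homomorphism which sends a variable with number $j$ to $2p^{j}$. \emph{Degrees in weight $\chi$ are always measured relative to $\sigma(\chi)$.} Thus $S(\chi)$ denotes a sphere of dimension $\sigma(\chi)$, and a class of degree $-2$ in the weight of a variable with number $j$ has dimension $2p^{j}-2$. After tensoring with $\Zp$ we shear by $\sigma$, so that degrees become actual degrees.

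A \emph{filtered} object is a diagram $F^{0}\leftarrow F^{1}\leftarrow\cdots$, with the Day tensor product. We write $X\langle i\rangle$ for the shift in filtration. The underlying object $F^{0}$, the associated graded $\gr$, and $\gr^{0}$ are symmetric monoidal functors which preserve colimits.

If $X$ is a finite filtered $R$-module, then $N\mapsto F^{1}(X\otimes_{R}N)$ is corepresented by a finite filtered module $D(X)$. Indeed, $D(R)=R\langle 1\rangle$ and $D(R\langle i\rangle)=R$ for $i\geq 1$, and corepresentable functors are closed under extensions. The underlying module of $D(X)$ is the dual of that of $X$. Given a new variable $e$, we say that
\[
\Sym_{R}(\Sigma^{-2}D(X)(e))
\]
is obtained by \emph{adjoining a generic class} of $X$. It carries the universal element of $F^{1}X$ of degree $-2$ and weight $e$. We often omit base changes from the notation.

If $C$ has a unit, we write $\overline{C}$ for its cofibre. If $C$ also has a unital multiplication $\mu$ and $x$ is a class as above, we write $C/x$ for the cofibre of $\mu(x\otimes-)\colon\Sigma^{-2}C(e)\langle 1\rangle\to C$.

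\begin{constr}
\label{con:universal}
Let $\bw$ be a word in the letters $\ls$ and $\lt$, which occur $k\leq r$ and $l\leq r$ times. We call its letters \emph{source} and \emph{target variables}, and number each kind separately, starting from $0$. We will define a filtered ring $\cW_{\bw}$, graded by these variables, and a unital map $f\colon B\to C$ of finite filtered modules.

For $\bw=\lt^{l}$ we write $\cU_{l}$ and $A_{l}$ for $\cW_{\bw}$ and $C$, and we will also define a unital multiplication on $A_{l}$. For every word, $B$ and $C$ will be the base changes of $A_{k}$ and $A_{l}$ along maps $\cU_{k}\to\cW_{\bw}\leftarrow\cU_{l}$, and so will inherit multiplications.

For the empty word, everything is the sphere. There are two ways to continue.
\begin{enumerate}
\item[($\lt$)] Adjoin a generic class $x$ of $C$. Replace $C$ by $C/x$, and $f$ by the composite $B\to C\to C/x$.
\item[($\ls$)] Adjoin a generic class of $\fib(f)$; this is a class $x$ of $B$ with a nullhomotopy of $f(x)$. Replace $B$ by $B/x$.
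\end{enumerate}
In both cases $x$ extends the corresponding map from $\cU_{l}$ or $\cU_{k}$ by one variable.

We still have to provide the multiplication on $A_{l}$, and the new map $f$ in step ($\ls$). They will be given by \textbf{Corollary \ref{cor:unique}}, whose proof for a given word uses them only for proper initial segments. We thus argue by induction on the length, treating the words $\lt^{l}$ first.
\end{constr}

The modules $B$ and $C$ have one cell $\tau_{I}$ for each set $I$ of source, respectively target, variables. It has degree $-|I|$, weight $e_{I}$ and filtration $|I|$.

The generators of $\cW_{\bw}$ have weights $e-e_{I}$, where $I$ consists of variables preceding $e$. The homomorphism sending the $i$-th letter to $2^{i}$ is positive on all of them. Hence $\cW_{\bw}$ is connected, and in each weight $C$ is a spectrum of finite type with a finite filtration.

The ring $R=\Fp\otimes\gr^{0}\cW_{\bw}$ is the last term of a tower. Its modules $E_{j}$ are the base changes to $\gr^{0}$ of the underlying modules of $\overline{C}$ or of $\fib(f)=\fib(\overline{B}\to\overline{C})$, according to the type of the step. We give the source variable with number $j$ the default weight $2r+j$, and the target variable with number $j$ the default weight $3r+j$.

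\begin{lemma}
\label{lem:weights}
This tower satisfies the hypotheses of \textbf{Theorem \ref{thm:instability}} with $\sum c_{j}\leq c$. At every test point, the weight of each variable lies in $[a,b]$.
\end{lemma}

\begin{proof}
Let $z$ be a test point over an initial segment with $k$ source and $l$ target variables. We regard $z$ as a map to the filtered ring $\KK$ with $F^{1}=0$. In this proof, $\overline{B}$, $\overline{C}$ and $E$ denote the fibres at $z$ of $\overline{B}$, $\overline{C}$ and $\fib(f)$. The fibre of $C$ is $\KK\oplus\overline{C}$, with $F^{1}=\overline{C}$, and likewise for $B$. We prove the following by induction.
\begin{enumerate}[label=(\roman*)]
\item A variable with number $j$ has weight in $[2r,4r(j+1)]$.
\item The weights of $H^{1}\overline{C}$ are default weights of target variables of the segment, and those of $H^{1}E$ are default weights of its source variables.
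\item The weights of $H^{2}\overline{B}$ lie in $[4r,4r(k+1)]$, and those of $H^{2}\overline{C}$ in $[4r,4r(l+1)]$.
\end{enumerate}
Assume these for the segment. The exact sequence
\[
0\to H^{1}E\to H^{1}\overline{B}\to H^{1}\overline{C}\to H^{2}E\to H^{2}\overline{B}
\]
shows that the weights of $H^{1}\overline{B}$ lie in $[2r,4r)$, and those of $H^{2}E$ in $[3r,4r(k+1)]$. A cell of $\overline{C}$ or $E$ of degree $-i$ has $i\geq 1$ and involves at most $i$ variables. It follows that the complex used in the next step is admissible, and that the next variable satisfies (i).

Suppose that the next step has type ($\lt$), with test pair $(y,s)$ and new cell $\tau$ of weight $s$. The cofibre sequence defining $C'=C/x$ gives an exact sequence
\[
0\to H^{1}\overline{C}\to H^{1}\overline{C}{}'\to\KK\tau\xrightarrow{\ y\ }H^{2}\overline{C}\to H^{2}\overline{C}{}'\to\tau\cdot H^{1}\overline{C}.
\]
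So $H^{1}\overline{C}$ grows only if $y=0$, and then by a class of the default weight. The weight of a new class in $H^{2}$ exceeds $s$ by a weight of $H^{1}\overline{C}$. The group $H^{1}E$ does not change, as $H^{1}\overline{C}\to H^{1}\overline{C}{}'$ is injective. This proves (ii) and (iii).

For a step of type ($\ls$), the same argument applies to the exact sequences
\[
0\to H^{1}E\to H^{1}E'\to\KK\tau\xrightarrow{\ y\ }H^{2}E,\qquad H^{2}\overline{B}\to H^{2}\overline{B}{}'\to\tau\cdot H^{1}\overline{B}.
\]
The map out of $\KK\tau$ is given by $y$ because of the last assertion of \textbf{Corollary \ref{cor:unique}}.

Finally, we count cells of degrees $-1$ and $-2$. For a variable with number $j$ we can take $\binom{j+1}{2}$ in a step of type ($\lt$), and $\binom{j+1}{2}+r$ in a step of type ($\ls$). The sum is at most $2\binom{r+1}{3}+r^{2}=c$.
\end{proof}

\begin{lemma}
\label{lem:gr}
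Each $\Fp\otimes\gr^{L}C$ is an $R$-module of finite type. At any point $z$ of $R$,
\[
z^{*}\gr\,\cW_{\bw}\simeq\bigotimes_{j}\Sym_{\KK}(x_{j}),\qquad z^{*}\gr\,C\simeq\bigotimes_{j}\Sym_{\KK}(x_{j})/x_{j}.
\]
Here $j$ runs over the target variables, and $x_{j}$ is a class in $\gr^{1}$ of degree $-2$ with the weight of that variable.
\end{lemma}

\begin{proof}
If the cells of $X$ have positive filtration, then those of $D(X)$ have filtration zero. Adjoining a generic class of $X$ then changes $\gr\,\cW$ only by base change along the map on $\gr^{0}$. This deals with steps of type ($\ls$).

In a step of type ($\lt$), we have a cofibre sequence $D(\overline{C})\to D(C)\to\cW\langle 1\rangle$. After adjoining $D(\overline{C})$, which is again a base change, it remains to attach one multiplicative cell $x_{l}$ of degree $-2$ in $\gr^{1}$. In particular, each $\gr^{L}$ is of finite type.

At $z$, the attaching map lies in $\pi_{-3}$ of the span of the earlier $x_{j}$, so it vanishes. This gives the first formula. By induction $z^{*}\gr^{1}C=0$ for the old module $C$. Hence the generic class is a multiple of $1\otimes x_{l}$ in $z^{*}\gr\,C\otimes\Sym(x_{l})$. Projecting along $D(C)\to\cW\langle 1\rangle$ shows that it equals $1\otimes x_{l}$. As $\mu$ is linear and unital, the self-map defining $C/x$ becomes multiplication by $x_{l}$. This gives the second formula.
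\end{proof}

\begin{thm}
\label{thm:connectivity}
For the target module $C$ of any word, the following hold.
\begin{enumerate}
\item For every weight $\chi$, the spectrum $(F^{0}C)_{\chi}$ is $(-c-2\|\chi\|/p)$-connective.
\item If $i\geq 1$ and $\chi$ has non-negative coordinates, then $\pi_{d,\chi}F^{i}C=0$ for all $d\leq 1-|\chi|$.
\end{enumerate}
\end{thm}

\begin{proof}
Connectivity can be checked after tensoring with $\Fp$. Let $2/p\leq\epsilon\leq 1/(3b)$; such numbers exist by \eqref{eq:ineq}. By \textbf{Lemmas \ref{lem:weights}}, \textbf{\ref{lem:gr}} and \textbf{\ref{lem:sym}}, the fibre of $\gr^{L}C$ at a test point vanishes unless $p$ divides $L$, and it has level at least $L(\epsilon a-3/p)$. By \textbf{Theorem \ref{thm:instability}}, $\gr^{L}C$ vanishes unless $p$ divides $L$, and $(\gr^{L}C)_{\chi}$ is
\[
\big(L(\epsilon a-3/p)-c-\epsilon\|\chi\|\big)\text{-connective}.
\]
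Taking $\epsilon=2/p$ gives (1), since $a\geq 2$.

For (2), take $\epsilon=1/(3b)$, so that $\epsilon a=1/(6r)$ and $\epsilon\|\chi\|=|\chi|/3$. Only terms with $L\geq p$ contribute to $F^{i}C$. Its connectivity is therefore at least $p/(6r)-3-c-|\chi|/3$, which exceeds $1-|\chi|$ by \eqref{eq:ineq}.
\end{proof}

\begin{cor}
\label{cor:unique}
Let $X$ be a tensor product of copies of $B$ and $C$. There is a unital filtered map $X\to C$, and it is unique up to homotopy. In particular:
\begin{enumerate}
\item $A_{l}$ has a unital multiplication, which is homotopy associative and commutative;
\item $f$ exists and is multiplicative up to homotopy;
\item in a step of type ($\ls$), the restriction of $f$ to the new cell is the generic nullhomotopy of $f(x)$.
\end{enumerate}
\end{cor}

\begin{proof}
Each cell of $\overline{X}$ has positive filtration, a non-negative weight $\chi$ and degree $-|\chi|$. The obstructions to existence and uniqueness lie in degrees $-|\chi|-1$ and $-|\chi|$, where they vanish by \textbf{Theorem \ref{thm:connectivity}}. For (3), two filtered nullhomotopies of $f(x)$ differ by an element of $\pi_{-1,e}F^{1}C=0$.
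\end{proof}

This completes \textbf{Construction \ref{con:universal}}. The filtrations have served their purpose, and we now state the outcome without them.

\begin{defin}
Let $R$ be a $\Gamma$-graded $\Zp$-algebra. A \emph{Koszul system} of length $k\leq r$ over $R$ is a homomorphism $\omega\colon\ZZ^{k}\to\Gamma$ together with a map of graded algebras $\omega_{!}(\Zp\otimes F^{0}\cU_{k})\to R$. We denote a system by the corresponding base change of $A_{k}$.

A \emph{morphism} of systems is a map of the same kind out of some $\cW_{\bw}$. Its source and target are its two restrictions, and it induces a unital map of modules $f\colon B\to C$.
\end{defin}

By construction, extending a system $C$ by one variable is the same as choosing a homogeneous class $y$ of degree $-2$ in $C$. We write $C/y$ for the extension.

\begin{rem}
We also allow a variable of degree zero. To do so, replace $R$ by $R[u^{\pm 1}]$, where $u$ has degree $-2$ and generates an additional grading, and multiply the class by $u$. This does not change the category of graded modules.
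\end{rem}

\begin{prop}
\label{prop:morphisms}
The empty system has a morphism to every system. Let $f\colon B\to C$ be a morphism, and let $x$ and $y$ be classes of degree $-2$ in $B$ and $C$. As long as all lengths are at most $r$, the following hold.
\begin{enumerate}[label=($\spadesuit$\arabic*)]
\item The composite $B\to C\to C/y$ is induced by a morphism.
\item A nullhomotopy of $f(x)$ extends $f$ to a morphism $B/x\to C$, which is given on the new cell by that nullhomotopy.
\item There is a morphism $B/x\to C/f(x)$ which, together with two copies of $f$, forms a map between the defining cofibre sequences.
\end{enumerate}
\end{prop}

\begin{proof}
The first statement uses the words $\lt^{l}$, and $(\spadesuit 1)$ and $(\spadesuit 2)$ are the two steps of the construction.

For $(\spadesuit 3)$, we work in the filtered universal case. This is the ring obtained from $\cW=\Zp\otimes\cW_{\bw}$ by adjoining a generic class $x$ of $B$, of weight $e$. The class $f(x)$ and its canonical nullhomotopy in $C/f(x)$ define a filtered map from $\cW_{\bw\lt\ls}$. We obtain a morphism $f'\colon B/x\to C/f(x)$. On the other hand, $f$ is multiplicative, so it induces a map of cofibres $f''$. Both maps extend $f$, so their difference factors through a map of filtered $\cW$-modules
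\[
\Sigma^{-1}B(e)\langle 1\rangle\to C/f(x).
\]

The part of the target in which $e$ has coefficient one is the cofibre of
\[
\Sigma^{-2}C(e)\langle 1\rangle\to\Sigma^{-2}C\otimes D(B)(e).
\]
This map is split by $D(B)\to\cW\langle 1\rangle$, so its cofibre is $\Sigma^{-2}C\otimes D(\overline{B})(e)$. The group containing the difference is thus built from the groups $\pi_{1-|\chi|,\chi}F^{1+|J|}C$ with $\chi=e_{I}+e_{J}$, where $I$ and $J$ are sets of source variables. These vanish by the connectivity bound of \textbf{Theorem \ref{thm:connectivity}}, which is preserved by tensoring with $\Zp$. Hence $f'\simeq f''$.
\end{proof}

\section{The Frobenius twist}
\label{sec:frobenius}

In this section we approximate $\cU_{k}$ by a derived commutative ring, and use the Frobenius of the latter to produce a second Koszul system. From here on, $\cU_{k}$ and $A_{k}$ denote the underlying unfiltered objects. The variables have weights $e_{0},\ldots,e_{k-1}$, and $x_{j}$ is the generic class in $A_{j}$.

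We will also need a smaller ring. For $k\geq 1$ let
\[
\cU_{k}^{\lin}=\cU_{k-1}\otimes S\{x\},
\]
where $S\{x\}$ is free on a class of degree $-2$ and weight $e_{k-1}$. The class $x\cdot 1$ in $A_{k-1}$ defines a map $\cU_{k}\to\cU_{k}^{\lin}$, along which $A_{k}$ becomes $A_{k-1}\otimes(S\{x\}/x)$. By \textbf{Lemma \ref{lem:sym}}, this module also satisfies the estimate of \textbf{Theorem \ref{thm:connectivity}}(1). In what follows, $\cU$ is either $\cU_{k}$ or $\cU_{k}^{\lin}$.

\begin{defin}
A $\cU$-module has \emph{uniform level at least $t$} if it is generated under colimits and extensions by the modules $\Sigma^{d}\cU(\chi)$ with $d-2\|{-\chi}\|/p\geq t$.
\end{defin}

Uniform levels are preserved by base change and add under tensor products. In particular, extended powers preserve uniform level at least zero. If $X$ has uniform level at least $t$, then \textbf{Theorem \ref{thm:connectivity}}(1) and subadditivity show that
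\begin{equation}
\label{eq:uniform}
(A_{k}\otimes_{\cU}X)_{\chi}\ \text{ is }\ (t-c-2\|\chi\|/p)\text{-connective}.
\end{equation}

We use the derived commutative rings of Bhatt and Mathew, as developed in \cite[\S4]{Rak}. These are algebras for the monad $\LSym$ of derived symmetric powers. The forgetful functor from graded derived rings to graded $\mathbb{E}_{\infty}$-algebras preserves limits and colimits.

Let $\cD$ be the value of its left adjoint on $\Zp\otimes\cU$; we write $\cD_{k}$ or $\cD_{k}^{\lin}$ accordingly. The ring $\cU$ is built from $S$ by attaching finitely many multiplicative cells, of degrees $|I|-2$ and weights $e_{j}-e_{I}$. The ring $\cD$ is built from $\Zp$ by attaching the same cells, with $\LSym$ in place of $\Sym$. Undoing the shearing, we regard $\cD$ as a $\cU$-algebra.

\begin{prop}
\label{prop:comparison}
Let $X$ be a $\cU$-module of uniform level at least zero. Then
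\[
A_{k}\otimes_{\cU}X\to A_{k}\otimes_{\cU}X\otimes_{\cU}\cD
\]
is an isomorphism on $\pi_{-2,pe_{j}}$ for every $j$.
\end{prop}

\begin{proof}
We claim that the cofibre of $\cU\to\cD$ has uniform level at least $p/2$. Given this, \eqref{eq:uniform} shows that in weight $pe_{j}$ the cofibre of our map is $(p/2-c-2b)$-connective. This number is non-negative by \eqref{eq:ineq}, which proves the result.

By the cell filtration, it is enough to estimate $Z=S\otimes_{\cU}\cD$. Let $T_{d}$ be the rings of \textbf{Lemma \ref{lem:lsym}}. Interchanging pushouts, we see that attaching a cell of degree $d$ to both $\cU$ and $\cD$ replaces $Z$ by $Z\otimes_{T_{d-1}}\Zp$. The cell filtration of the $T_{d-1}$-module $\Zp$ filters this with quotients $Z\otimes(T_{d})_{m}$.

Thus $Z$ is an extension of tensor products $\bigotimes_{\gamma}(T_{d_{\gamma}})_{m_{\gamma}}$, where $\gamma$ runs over the cells of $\cU$. If all $m_{\gamma}$ vanish, the product is $\Zp$, and the cofibre of $S\to\Zp$ is $(2p-2)$-connective. Otherwise, put $m=\sum m_{\gamma}$. By \textbf{Lemma \ref{lem:lsym}}, the product vanishes unless $m\geq p$, and it is $m$-connective. Its weight $\chi$ satisfies $\|{-\chi}\|\leq m(r-1)b$. By \eqref{eq:ineq}, its uniform level is at least $m-m/2\geq p/2$.
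\end{proof}

A derived $\Fp$-algebra has a natural Frobenius endomorphism, which on discrete rings is the $p$-th power map \cite[\S2]{Hol}. We need a graded version. By descent, $\Gamma$-graded algebras are the same as algebras over the classifying stack of the torus $\mathrm{Spec}\,\Fp[\Gamma]$. A graded derived $\Fp$-algebra $D$ thus gives a cosimplicial derived ring over the functions on the nerve of the torus. The Frobenius of the torus is induced by multiplication by $p$ on $\Gamma$. By naturality, we obtain a natural map of graded algebras
\[
\phi\colon p_{!}D\to D,
\]
which preserves degrees and multiplies weights by $p$.

Applying this to $\cD_{k}/p=\Fp\otimes_{\Zp}\cD_{k}$, we can pull back the tautological system to a system $\phi^{*}A_{k}$ over $\cD_{k}/p$. Its variables are the classes $\phi(x_{j})$, of degree $-2$ and weight $pe_{j}$. The next result views it as a system over $\cD_{k}$ with one more variable.

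\begin{prop}
\label{prop:twist}
There are systems $B_{k}$ of length $k$ and classes $\beta_{k}$ in $B_{k}$, defined over $\cD_{k}$ for $0\leq k\leq r$, with the following properties.
\begin{enumerate}
\item We have $\beta_{0}=p$, and $B_{k+1}=B_{k}/\beta_{k}$ for $k<r$.
\item For $k\geq 1$ there is an equivalence of $\cD_{k}$-modules $B_{k}\simeq\phi^{*}A_{k-1}$. It restricts to the unit on $B_{1}\simeq\cD_{k}/p$, and takes $\beta_{k}$ to $\phi(x_{k-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
We construct morphisms of systems $h_{k}\colon B_{k}\to\phi^{*}A_{k-1}$ over $\cD_{k-1}/p$ such that the composite
\[
B_{k}\to\Fp\otimes_{\Zp}B_{k}\xrightarrow{\ h_{k}\ }\phi^{*}A_{k-1}
\]
is an equivalence. For $k=1$, apply $(\spadesuit 2)$ to the canonical nullhomotopy of $p$ in $\Fp$. Given $h_{k}$, base change to $\cD_{k}$ and let $\beta_{k}$ correspond to $\phi(x_{k-1})$. Then $(\spadesuit 3)$ provides $h_{k+1}$. The new composite is an equivalence, since it is the cofibre of a square whose two other comparison maps are equivalences.
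\end{proof}

\section{The construction of Smith--Toda complexes}
\label{sec:construction}

We are ready to prove the main result. We want to send $x_{k}$ to the Frobenius twist of $x_{k-1}$, but we cannot impose this relation in the universal example without destroying its grading. Instead, we only ask that the twist become null in $A_{k+1}$. We keep \textbf{Assumption \ref{ass}}.

\begin{constr}
\label{con:main}
For $0\leq k\leq r$ we construct
\begin{enumerate}
\item a graded $\cU_{k}$-algebra $\cP_{k}$ of uniform level at least zero,
\item a morphism $f_{k}\colon B_{k}\to A_{k}$ of systems over $\cP_{k}\otimes_{\cU_{k}}\cD_{k}$,
\item a class $y_{k}$ in $A_{k}\otimes_{\cU_{k}}\cP_{k}$ which lifts $f_{k}(\beta_{k})$, and
\item a ring map $\xi\colon\bigoplus_{\chi}(\cP_{k})_{\chi}\to S$.
\end{enumerate}
We begin with $\cP_{0}=S$ and $y_{0}=p$. For $k\geq 1$, the class $y_{k}$ will have degree $-2$ and weight $pe_{k-1}$. In all cases its dimension is $2p^{k}-2$, which is that of $x_{k}$.

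Suppose that these data are given for some $k<r$, and put $\cP'=\cP_{k}\otimes_{\cU_{k}}\cU_{k+1}$. The image of $y_{k}$ in $A_{k+1}$ is classified by a map $\Sym(M)\to\cP'$, where $M$ is a shift of $A_{k+1}^{\vee}$. Let $\cP_{k+1}$ be its pushout along the augmentation of $\Sym(M)$. This is the universal $\cP'$-algebra with a nullhomotopy of $y_{k}$ in $A_{k+1}$.

It has a filtration with quotients $\cP'\otimes\Sym^{m}(\Sigma M)$. The cells of $\Sigma M$ have degree $|I|+1$ and weight $-e_{I}$ if $k=0$, and degree $|I|-1$ and weight $pe_{k-1}-e_{I}$ if $k\geq 1$. Since $2b/p\leq 1/3$, their uniform levels are at least $1$ and $2a-1$, respectively. This gives (1).

By $(\spadesuit 1)$ and $(\spadesuit 2)$, the nullhomotopy extends $f_{k}$ to a morphism $f_{k+1}\colon B_{k+1}\to A_{k+1}$. By \textbf{Proposition \ref{prop:comparison}}, the class $f_{k+1}(\beta_{k+1})$ has a unique lift $y_{k+1}$. Finally, we extend $\xi$ to $\cP'$ by sending $x_{k}$ to $\xi(y_{k})$. This class has a canonical nullhomotopy in the base change of $A_{k+1}=A_{k}/x_{k}$, which extends $\xi$ to $\cP_{k+1}$.
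\end{constr}

Let $X_{k}$ be the base change of $A_{k}$ along $\xi$. It is a finite homotopy associative and commutative ring spectrum, and $X_{k+1}=X_{k}/\xi(y_{k})$ for $k<r$. We define the finite spectrum $X_{r+1}$ by the same formula.

Let $v_{j}\in MU_{*}$ be the coefficient of $t^{p^{j}}$ in the $p$-series, and let $I_{k}=(v_{0},\ldots,v_{k-1})$.

\begin{prop}
\label{prop:detection}
For $0\leq k\leq r+1$, the unit induces an isomorphism $MU_{*}/I_{k}\simeq MU_{*}X_{k}$. For $k\leq r$, the Hurewicz image of $\xi(y_{k})$ is a unit multiple of $v_{k}$.
\end{prop}

\begin{proof}
Both claims are clear for $k=0$. Suppose that they hold for $k-1$. The self-map of $X_{k-1}$ defining $X_{k}$ acts on the cyclic module $MU_{*}/I_{k-1}$ as a unit multiple of $v_{k-1}$. This is injective, which gives the first claim for $k$.

For the second claim, let $v\in MU_{*}$ be a unit multiple of $v_{k-1}$ lifting the Hurewicz image of $\xi(y_{k-1})$, with $v=p$ if $k=1$. It defines a map $S\{x\}\to MU$, and it factors $\cP_{k}\to S\to MU$ through
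\[
\cV=\cP_{k}\otimes_{\cU_{k}}\cU_{k}^{\lin}.
\]
We will compute $y_{k}$ over $\cV$.

The nullhomotopy of $y_{0}$ gives a map $\nu\colon S/p\otimes\cV\to A_{k}$. The unit of $A_{k-1}$ gives a map $\cV/x\to A_{k}$. Multiplying them, we extend $\nu$ to a $\cV$-linear map
\[
\rho\colon S/p\otimes\cV/x\to A_{k}.
\]

Over $\cD_{k}^{\lin}$ we have $x_{k-1}=x\cdot 1$, so that $\phi(x_{k-1})=\phi(x)\cdot 1$. Here $\phi(x)$ comes from the free derived $\Fp$-algebra on $x$. By \textbf{Proposition \ref{prop:twist}}, $\beta_{k}$ is the image of $\phi(x)$ under $B_{1}\to B_{k}$. The restriction of $f_{k}$ to $B_{1}$ is $\nu$, by $(\spadesuit 2)$. Hence $f_{k}(\beta_{k})=\nu(\phi(x))$.

By \textbf{Lemma \ref{lem:theta}}, the reduction of $\phi(x)$ modulo $x$ lifts to a generator $\theta$ of $\pi_{-2}(S/p\otimes S\{x\}/x)$ in exponent $p$. Thus $y_{k}$ and $\rho(\theta)$ agree after base change to $\cD_{k}^{\lin}$. By \textbf{Proposition \ref{prop:comparison}}, applied to $\cU_{k}^{\lin}$ and $X=\cV$, they already agree over $\cV$.

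After base change to $MU$, the map $\rho$ becomes a unital $MU$-linear map $S/p\otimes MU/v\to MU\otimes X_{k}$. By \textbf{Lemma \ref{lem:mu}}, it takes $\theta$ to a unit multiple of $v_{k}$.
\end{proof}

\begin{thm}
\label{thm:main}
If $p>2(n+1)^{4}$, then $V(n)$ exists. If $p>2(n+2)^{4}$, then it can be chosen to be a homotopy associative and homotopy commutative ring spectrum.
\end{thm}

\begin{proof}
We have $BP_{*}X_{k}=BP_{*}\otimes_{MU_{*}}MU_{*}X_{k}$, which by \textbf{Proposition \ref{prop:detection}} is $BP_{*}/I_{k}$. It is generated by the image of $S\to X_{k}$, so its comodule structure is the canonical one. Thus $X_{k}$ is a $V(k-1)$.

For the first statement, the case $n=0$ is the Moore spectrum; otherwise take $r=n$ and $X_{r+1}$. For the second, take $r=n+1$ and $X_{r}$.
\end{proof}

\begin{cor}
\label{cor:greek}
If $n\geq 1$ and $p>2(n+1)^{4}$, then $\alpha_{t}^{(n)}\in\mathrm{Ext}^{n}_{BP_{*}BP}(BP_{*},BP_{*})$ is a permanent cycle for all $t\geq 1$.
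\end{cor}

\begin{proof}
Take $r=n$. The class $\xi(y_{n})^{t}\in\pi_{*}X_{n}$ realizes a unit multiple of $v_{n}^{t}$. The cofibre sequences defining $X_{1},\ldots,X_{n}$ realize the short exact sequences used to define $\alpha_{t}^{(n)}$, up to units. The result follows from the geometric boundary theorem \cite[Theorem 2.3.4]{Rav}.
\end{proof}

\begin{rem}
The exponent $4$ comes from the inequality $p>6r(c+4)$. The constant $c$, which is cubic in $r$, counts the linear and quadratic coefficients of the Koszul differential. The remaining factor of $r$ reflects the nilpotence class of a Lie algebra of dimension $r$.
\end{rem}

\appendix

\section{Connectivity of symmetric powers}

This appendix collects the estimates for free algebras on one generator which were used above.

\begin{lemma}
\label{lem:sym}
Over $\Fp$ or $\KK$, let $\iota_{d}$ be a generator of degree $d$.
\begin{enumerate}
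\item We have $\pi_{*}\Sym(\iota_{0})=\pi_{0}\Sym(\iota_{0})\otimes G$, where the first factor is polynomial on $\iota_{0}$. The algebra $G$ is concentrated in exponents $m$ divisible by $p$, and there in degrees at least $m(2p-3)/p$.
\item The module $\Sym^{m}(\iota_{-1})$ is $(-1-2m/p)$-connective.
\item The part of $\Sym(\iota_{-2})/\iota_{-2}$ of exponent $m$ vanishes unless $p$ divides $m$, and it is $(-3m/p)$-connective.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Part I, \S4]{CLM}, for $d=0,1$ the ring $\pi_{*}\Sym(\iota_{d})$ is free graded commutative on $\iota_{d}$ and on certain iterated Dyer--Lashof operations applied to it. A sequence of $j\geq 1$ operations has exponent $p^{j}$. The first operation raises the degree by at least $2p-3$, and each later one multiplies it by at least $p$. So each such generator of exponent $m$ has degree at least $m(2p-3+d)/p$.

This gives (1). As $\iota_{1}$ is exterior, it also shows that $\Sym^{m}(\iota_{1})$ is $(2m-1-2m/p)$-connective. Now (2) and (3) follow from the shearing equivalence $\Sym^{m}(\iota_{d-2})\simeq\Sigma^{-2m}\Sym^{m}(\iota_{d})$.
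\end{proof}

\begin{lemma}
\label{lem:lsym}
Over $\Zp$, let $T_{d}=\Zp\otimes_{\Sym(\iota_{d})}\LSym(\iota_{d})$, graded by the exponent. Then $\Zp\otimes_{T_{d-1}}\Zp\simeq T_{d}$, and $(T_{d})_{m}=0$ for $0<m<p$. If $d\geq-2$, then $(T_{d})_{m}$ is $m$-connective.
\end{lemma}

\begin{proof}
The first claim follows by interchanging pushouts. The second holds because $\Sym^{m}\simeq\LSym^{m}$ for $m<p$. Each $(T_{d})_{m}$ is of finite type, so for the last claim we can work modulo $p$.

Say that $T_{d}$ has slope $\kappa$ if $(T_{d})_{m}$ is $\kappa m$-connective for all $m$. Since $\LSym(\iota_{0})$ is polynomial, the Tor spectral sequence and \textbf{Lemma \ref{lem:sym}}(1) show that $T_{0}$ has slope $(2p-3)/p$. Bar constructions preserve slopes, which deals with $d\geq 0$.

Next, suppose that $T_{d}$ has slope $\kappa$. We show by induction on $m$ that $(T_{d-1})_{m}$ is $(\kappa-1/p)m$-connective, and we can assume that $m\geq p$. The bar filtration of $(T_{d})_{m}$ begins with $\Sigma(T_{d-1})_{m}$. The other quotients are at least double suspensions of tensor products of parts of smaller exponent. Hence the connectivity of $(T_{d-1})_{m}$ is at least
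\[
\min\big(\kappa m-1,\ (\kappa-1/p)m\big)=(\kappa-1/p)m.
\]
It follows that $T_{-1}$ and $T_{-2}$ have slope $(2p-5)/p\geq 1$.
\end{proof}

\begin{lemma}
\label{lem:theta}
Let $x$ have degree $-2$. In exponent $p$, the map
\[
\pi_{-2}(S/p\otimes S\{x\}/x)\to\pi_{-2}(\LSym_{\Fp}(x)/x)
\]
is an isomorphism of groups of order $p$, and the target is generated by $\phi(x)$.
\end{lemma}

\begin{proof}
The homology of $\Sigma_{p}$ shows that in exponent $p$, the spectrum $S\{x\}/x$ has one cell in each of the degrees $-3$ and $-2$, and its other cells lie in degrees at least $2p-5$. So the source is $\pi_{-2}(\Sym_{\Fp}(x)/x)=\Fp$. The cofibre of $\Sym^{p}\to\LSym^{p}$ is $(T_{-2})_{p}$, which is $p$-connective, so the map is an isomorphism.

In exponent $p$, dividing by $x$ only removes the class $x^{p}$ of degree $-2p$. It remains to check that $\phi(x)\neq 0$. If it vanished, then the Frobenius would be zero on $\pi_{-2}$ of every derived $\Fp$-algebra. However, it is the identity on the cochains of $S^{2}$, which form the limit of a constant diagram with value $\Fp$.
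\end{proof}

\section{A power operation in complex cobordism}

Here we evaluate the class $\theta$ in $MU$. The calculation is a consequence of Quillen's formula for the total power operation; compare \cite[\S1]{OAI}.

Let $v=p$ if $j=0$, and let $v$ be a unit multiple of $v_{j}$ if $j\geq 1$. Let $S\{x\}\to MU$ send a generator of dimension $d=2p^{j}-2$ to $v$. In even degrees, the homotopy of $S/p\otimes MU/v$ is $MU_{*}/(p,v)$.

\begin{lemma}
\label{lem:mu}
Let $\theta$ generate the source of the map in \textbf{Lemma \ref{lem:theta}}. Its image in $MU_{*}/I_{j+1}$ is a unit multiple of $v_{j+1}$.
\end{lemma}

\begin{proof}
Under the Thom isomorphism, the composite $(S^{d})^{\otimes p}_{hC_{p}}\to\Sym^{p}(S^{d})\to MU$ is the total power operation
\[
P(v)\in MU^{*}(BC_{p})=MU_{*}[[t]]/[p](t).
\]
Since $[p](t)\equiv 0$ modulo $(p,t^{p})$, the Gysin sequence provides a class $\zeta\in(MU/p)_{2p-2}BC_{p}$ whose pairing with a power series is its coefficient of $t^{p-1}$. Its image in $H_{2p-2}(\Sigma_{p};\Fp)$ is non-zero.

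By the cell structure described in \textbf{Lemma \ref{lem:theta}}, the $MU/p$-homology of $(S\{x\}/x)_{p}$ in the dimension of $\theta$ has order $p$ and is detected in ordinary homology. So $\zeta$ and $\theta$ have the same image in it, up to a unit. It is therefore enough to compute the coefficient of $t^{p-1}$ in $P(v)$.

The transfer of $1$ is $\langle p\rangle(t)=[p](t)/t$. If $j=0$, then
\[
P(p)=p+(p^{p-1}-1)\langle p\rangle(t)\equiv-v_{1}t^{p-1}\pmod{p,\,t^{p}},
\]
as needed.

Let $j\geq 1$ and $N=p^{j+1}-p^{j}$. Modulo $I_{j}$ we can write
\[
[p](t)/t^{p^{j}}=v_{j}U(t)+t^{N}(v_{j+1}+O(t)),\qquad U(0)=1.
\]
Let $Q$ be the quotient of $(MU_{*}/I_{j})[[t]]$ by this series. As $v_{j}$ is a non-zero-divisor modulo $I_{j}$, the element $t$ is a non-zero-divisor in $Q$. The transfer vanishes in $Q$, so $P\colon MU_{*}\to Q$ is a ring homomorphism.

If $G$ is the universal formal group law, then
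\[
\psi(X)=\prod_{i=0}^{p-1}\big(X+_{G}[i](t)\big)
\]
is a homomorphism $G\to P_{*}G$ \cite{Qui,Ando}. Its derivative at zero is $\psi'(0)=-t^{p-1}(1+O(t))$, so it is an isomorphism over $Q[t^{-1}]$. Comparing the leading terms of the two $p$-series gives
\[
P(v_{j})\,\psi'(0)^{p^{j}-1}=v_{j}=-t^{N}(v_{j+1}+O(t)).
\]
Since $N-(p-1)(p^{j}-1)=p-1$, we deduce that $P(v_{j})=-t^{p-1}(v_{j+1}+O(t))$ in $Q$. Finally, $N\geq p$, so that $Q/t^{p}=(MU_{*}/I_{j+1})[t]/t^{p}$, and the result follows.
\end{proof}

\end{document}
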